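\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\DD{\mathbb{D}}
\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\def\cH{\mathcal{H}}
\def\cK{\mathcal{K}}
\def\cO{\mathcal{O}}
\def\cR{\mathcal{R}}
\def\eps{\varepsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}

\begin{document}

\title{Trapping of water waves by a simply connected submerged body}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The linear theory of water waves around a fixed body loses uniqueness at the frequencies where the body supports a trapped mode, that is, a free oscillation of finite energy. The known trapping structures in open water have several pieces, are toroidal, or enclose a part of the free surface. We show that none of these features is necessary: for every frequency there is a single smooth body, diffeomorphic to a ball and totally submerged in deep three-dimensional water, which supports a trapped mode. It can be obtained from any submerged body of revolution with a flat top, of that topological type, by deforming an arbitrarily small disc of the boundary. The deformation is not axisymmetric, so infinitely many radiation coefficients have to be cancelled at once.
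\end{abstract}

\section{Introduction}

The water-wave problem asks for the small time-harmonic motion of an ideal fluid with a free surface in the presence of a rigid body. The velocity potential is harmonic, has zero normal derivative on the body, and satisfies $\partial_zu=\nu u$ on the mean free surface $z=0$, where $\nu>0$ is the square of the frequency divided by gravity. The radiation and diffraction problems are uniquely solvable precisely when the homogeneous problem has no nonzero solution of finite energy \cite{KMV}. Such a solution is called a \emph{trapped mode}. Deciding which bodies have none is the uniqueness problem of the theory, which appears in Ursell's list of unsolved problems \cite{U92}. The first general answer was given by John.

\begin{theorem}[\cite{John}; see also {\cite[Chapter 3]{KMV}}]\label{thm:John}
Let a bounded smooth body cross the free surface transversally along one closed curve. If every vertical half-line descending from the free surface stays in the water, then there is no trapped mode for any $\nu>0$.
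\end{theorem}

A submerged body never satisfies this hypothesis. Uniqueness for such bodies was proved by Ursell for a circular cylinder \cite{U50}, and under various geometric restrictions by Maz'ya \cite{Maz}, Hulme \cite{Hulme}, and Simon and Ursell \cite{SiU}. The restrictions were long thought to be technical, until M.~McIver found a two-dimensional trapped mode for a pair of surface-piercing bodies \cite{McI96}, and later for a pair of submerged ones \cite{McI00}. In three dimensions, trapping structures which enclose a part of the free surface were constructed in \cite{MM,KM}, and without axial symmetry in \cite{MN}. For a totally submerged three-dimensional body, the closest result to ours is that of McIver and Porter \cite{MP}, who gave strong numerical evidence that certain elliptical tori trap waves. See \cite{LM} for a survey.

In each of these examples the oscillation takes place between two parts of the structure or inside its hole. This leaves the case of one submerged body with no hole. As far as we know, it has remained open whether uniqueness always holds in that case, and no trapped mode has been rigorously shown to exist for any smooth, bounded, totally submerged body in deep three-dimensional open water.

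Two difficulties stand in the way of an example. Without axial symmetry, the far field is a function on a circle and all of its Fourier coefficients must vanish, so one cannot expect to succeed by adjusting finitely many parameters, as in \cite{MP}. The inverse method of \cite{McI96,MM,MN} avoids this by prescribing a potential without waves and taking one of its stream surfaces as the body. For a submerged body, however, that surface has to be closed, and closed stream surfaces of a three-dimensional flow do not in general survive a perturbation.

Our purpose is to show that uniqueness fails for a single smooth submerged body diffeomorphic to a ball. The precise statement is Theorem \ref{thm:main}. We start with a body of revolution and modify its top in two ways. First we raise slender spires almost to the free surface. The thin layers of water above them resonate, and act on the rest of the fluid as point sources. These sources are arranged along two circles so that they radiate very little. Then we surround the spires with a small ripple, which cancels the remaining radiation exactly. The heights of the spires and the shape of the ripple are found together as a fixed point. The main estimate is Proposition \ref{prop:waves}, on standing waves of large angular frequency. It allows us to solve for the ripple without a loss of derivatives.

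Several ingredients come from earlier work. The vertical average in Section \ref{sec:prelim} is the one used by John for Theorem \ref{thm:John}. Ring sources without waves appear in \cite{MM}. Thin layers above a submerged body were used to produce trapped modes below the continuous spectrum of a canal in \cite{N08,CDN}. Tuning a boundary by a fixed point argument, so as to cancel finitely many scattering coefficients, is Nazarov's method of enforced stability \cite{N13}; see \cite{BNT} for water waves. We look for the ripple in the range of an adjoint operator multiplied by a flat weight, as Corvino did for the scalar curvature equation \cite{Cor}. Our bounds in the limit of slender spires follow the compactness--uniqueness scheme familiar from control theory \cite{BLR}.

\section{Water-wave problem and main result}\label{sec:main}

We write points of $\RR^3$ as $(x',z)$, with polar coordinates $(\rho,\theta)$ for $x'\in\RR^2$, and denote by $\nabla'$ the gradient in $x'$. The free surface is $F=\{z=0\}$. A \emph{submerged body} is a bounded connected open set $D$ with $C^\infty$ boundary such that $\overline D\subset\{z<0\}$ and the water domain $W=\{z<0\}\setminus\overline D$ is connected.

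\begin{definition}\label{def:trapped}
A \emph{trapped mode} of $D$ with parameter $\nu>0$ is a solution $u\not\equiv0$ of
\begin{equation}\label{WW}
\left\{
\begin{aligned}
\Delta u&=0&&\text{in }W,\\
\partial_zu&=\nu u&&\text{on }F,\\
\partial_nu&=0&&\text{on }\partial D,
\end{aligned}
\right.
\qquad\text{with}\qquad
\int_W|\nabla u|^2+\int_F|u|^2<\infty .
\end{equation}
\end{definition}

\begin{definition}\label{def:flat}
A submerged body $D_0$ is a \emph{body of revolution with a flat top} if it is invariant under rotations about the $z$-axis and there are $h,R_0>0$ such that $D_0\subset\{z<-h\}$ and $\partial D_0$ contains the disc $\{\rho\le R_0,\ z=-h\}$.
\end{definition}

After decreasing $R_0$ we may assume that $R_0<h$ and that $D_0$ contains the cylinder $\{\rho\le R_0,\ -h-R_0\le z<-h\}$. Given $b\in C_0^\infty(\{|x'|<R_0\})$ with $-R_0<b<h$, let $D_b$ be the body obtained by replacing the top disc with the graph $z=-h+b(x')$, and let $W_b$ be its water domain. Then $D_b$ is a submerged body, and $\overline{D_b}$ is diffeomorphic to $\overline{D_0}$.

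\begin{theorem}\label{thm:main}
Let $D_0$ be a body of revolution with a flat top. For all $\nu>0$ and $\delta\in(0,R_0)$ there is $b\in C_0^\infty(\{|x'|<\delta\})$, with $-\delta<b<h$, such that $D_b$ has a trapped mode with parameter $\nu$.
\end{theorem}

The bodies $D_b$ and $D_0$ differ by a set of volume at most $\pi\delta^2h$. Taking for $D_0$ a ball whose top has been slightly flattened, keeping it smooth and convex, we obtain the following.

\begin{corollary}
For every $\nu>0$ there is a submerged body with a trapped mode whose closure is diffeomorphic to a closed ball. It can be chosen so that its intersection with each vertical line is connected, and so that it differs from a given submerged ball by a set of arbitrarily small volume.
\end{corollary}

For such a body the free surface is the whole plane and the water domain is simply connected. Hence the geometric hypotheses in the uniqueness theorems for submerged bodies cannot be replaced by these topological ones.

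The bodies we construct are far from convex, and they come very close to the free surface. The theorem does not decide uniqueness for convex bodies, and its proof gives no lower bound on the distance from $D_b$ to $F$.

\section{Preliminaries and organization of the paper}\label{sec:prelim}

By a dilation we take $\nu=1$, and we decrease $R_0$ so that $R_0\le\min(1,\delta)$. If $D_0$ has a trapped mode, the theorem holds with $b=0$. \emph{We assume from now on that it has none.} All functions are real valued. We fix $R$ with $\overline{D_0}\subset\{\rho<R\}$, and we put
\[
r_0=R_0/24,\qquad Y_m(\theta)=\cos m\theta\quad(m\ge0),\qquad Y_m(\theta)=\sin|m|\theta\quad(m<0).
\]
A function is \emph{of type $m$} if it has the form $f(\rho,z)Y_m(\theta)$.

For $W=W_b$, let $\cE(W)$ be the Hilbert space of functions which are $H^1$ on bounded parts of $W$ and have finite norm
\[
\|u\|^2=\int_W|\nabla u|^2+\int_Fu^2 .
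\]
We set
\[
B(u,\psi)=\int_W\nabla u\cdot\nabla\psi-\int_Fu\psi,
\]
and write $B_0$ for this form on $W_0$. By elliptic regularity, a trapped mode is the same as a nonzero $u\in\cE(W)$ with $B(u,\psi)=0$ for all $\psi\in\cE(W)$.

For $|x'|>R$ define John's average $Mu(x')=2\int_{-\infty}^0u(x',z)e^z\,dz$. Integration by parts gives
\begin{equation}\label{Mparts}
u(x',0)=\tfrac12Mu(x')+\int_{-\infty}^0\partial_zu\;e^z\,dz .
\end{equation}
Thus $M$ is bounded from $\cE(W)$ to $H^1(\{|x'|>R\})$. If $w\in H^1(\RR^2)$ is supported in $|x'|>R$, then $M(we^z)=w$, and \eqref{Mparts} yields
\begin{equation}\label{Helm}
B(u,we^z)=\frac12\int_{\RR^2}\big(\nabla Mu\cdot\nabla w-Mu\;w\big)\,dx'.
\end{equation}
Also, by \eqref{Mparts} and the Cauchy--Schwarz inequality,
\begin{equation}\label{Johnineq}
u(x',0)^2\le\frac12\int_{-\infty}^0|\partial_zu|^2dz\qquad\text{where }Mu(x')=0 .
\end{equation}

For $L>6R$ let $F_L=F\cap\{\rho<L\}$ and
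\[
X(W)=\{u\in\cE(W):\ Mu=0\text{ for }|x'|>L\}.
\]
By \eqref{Johnineq}, on this closed subspace we have $B(u,u)\ge\frac12\|\nabla u\|_{L^2}^2-\int_{F_L}u^2$, and therefore
\begin{equation}\label{Garding}
\|u\|^2\le3B(u,u)+4\int_{F_L}u^2,\qquad u\in X(W).
\end{equation}
The trace on $F_L$ is compact, so $B$ defines a Fredholm operator of index zero from $X(W)$ to its dual. We call a form \emph{invertible} when the operator it defines is. The next lemma tells which elements of the kernel are trapped modes.

\begin{lemma}\label{lem:crit}
Let $u\in X(W)$ satisfy $B(u,\psi)=0$ for all $\psi\in X(W)$. Then, for $\psi\in\cE(W)$, the number $B(u,\psi)$ depends only on the trace of $M\psi$ on the circle $|x'|=L$. Suppose that for every $m\in\ZZ$ it vanishes for some $\psi$ for which this trace is $Y_m$. Then $u$ is zero or a trapped mode.
\end{lemma}

\begin{proof}
If the trace is zero, then $w=\mathbf 1_{\{|x'|>L\}}M\psi$ belongs to $H^1(\RR^2)$ and $\psi-we^z\in X(W)$. Moreover $B(u,we^z)=0$ by \eqref{Helm}. This proves the first claim. The map from $\cE(W)$ to $H^{1/2}$ of the circle has a bounded right inverse, with values of the form $we^z$. So $B(u,\cdot)$ defines a continuous functional on $H^{1/2}$, a space in which the $Y_m$ have dense span.
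\end{proof}

We shall use two elementary facts about harmonic functions. Put
\[
Q=\{\rho<R_0,\ -h-R_0<z<R_0\},\qquad Q_0=Q\cap W_0=\{\rho<R_0,\ -h<z<0\}.
\]
Let $u\in H^1(Q_0)$ be harmonic, with $\partial_zu=0$ at $z=-h$ and $\partial_zu=u$ at $z=0$. Then $u$ extends harmonically to $Q$, with $\|u\|_{L^2(Q)}\le C\|u\|_{L^2(Q_0)}$. One reflects it evenly across $z=-h$, and for $z>0$ one sets
\[
u(x',z)=u(x',-z)+2\int_0^ze^{z-t}u(x',-t)\,dt .
\]
We always regard such functions as extended in this way.

Next, let $K$ be a compact, convex, rotation invariant subset of an open set $\mathcal U$. There is $C_0=C_0(K,\mathcal U)$ such that, for $m\ge0$,
\begin{equation}\label{Taylor}
|f(\rho,z)|\le C_0^{m+1}\rho^m\|u\|_{L^2(\mathcal U)}\quad\text{on }K,\qquad\text{if }u=fY_m\text{ is harmonic in }\mathcal U .
\end{equation}
Indeed, $t\mapsto u(t,0,z)$ vanishes to order $m$ at $t=0$, and its $m$-th derivative is bounded on $K$ by $C_0^{m+1}m!\,\|u\|_{L^2(\mathcal U)}$.

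The proof of Theorem \ref{thm:main} occupies the remaining three sections. Section \ref{sec:waves} concerns the unperturbed body: we estimate its standing waves, choose the ring sources, and define the ripples. In Section \ref{sec:spires} we add the spires and show that they reproduce the field of the ring sources. The fixed point is found in Section \ref{subsec:fixed}, and in Section \ref{subsec:norad} we check that it gives a trapped mode.

\section{Standing waves, ring sources and ripples}\label{sec:waves}

\subsection{Standing waves}

\begin{lemma}\label{lem:L}
The form $B_0$ is invertible on $X(W_0)$ for all but countably many $L$.
\end{lemma}

\begin{proof}
The angular Fourier components of an element of the kernel are again in the kernel. Fix $m$, and call $L$ exceptional if the kernel contains a nonzero function of type $m$. It suffices to show that every exceptional value is followed by an open interval of values which are not exceptional.

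Let $u_1\ne0$ be such a function for the value $L_1$, and write $Mu_1=v_1(\rho)Y_m$. By \eqref{Helm}, $v_1$ solves Bessel's equation on $(R,L_1)$, and $v_1(L_1)=0$. Let $\tilde v$ be its continuation to $(R,\infty)$ as a solution. Lemma \ref{lem:crit}, \eqref{Helm} and Green's formula give
\begin{equation}\label{flux}
B_0(u_1,\psi)=\frac12\int_{|x'|=L_1}\tilde v'(L_1)\,Y_m\,M\psi\,ds,\qquad\psi\in\cE(W_0).
\end{equation}
Since $u_1$ is not a trapped mode, $\tilde v'(L_1)\neq0$. Hence $\tilde v(L)\ne0$ for all $L>L_1$ close to $L_1$.

For such an $L$, take $w\in H^1(\RR^2)$ equal to $0$ for $\rho<L_1$ and to $\tilde vY_m$ for $L_1<\rho<L$. By \eqref{Helm} and \eqref{flux}, the function $\tilde u=u_1+we^z$ satisfies $B_0(\tilde u,\psi)=0$ whenever $M\psi=0$ for $\rho>L$. Let $u_2$ be a function of type $m$ in the kernel for the value $L$, with $Mu_2=v_2Y_m$. Then $B_0(u_2,\tilde u)=0$, and formula \eqref{flux} for $u_2$ gives $v_2'(L-)\,\tilde v(L)=0$. The same formula now shows that $B_0(u_2,\cdot)=0$ on $\cE(W_0)$. As $D_0$ has no trapped mode, $u_2=0$.
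\end{proof}

For $L$ as in the lemma, fix $\chi\in C_0^\infty((R,\infty))$ with $\chi(L)=1$. For $m\in\ZZ$, the \emph{standing wave} $\Psi_m$ is the unique function such that
\begin{equation}\label{Psi}
\Psi_m-\chi(\rho)Y_me^z\in X(W_0),\qquad B_0(\Psi_m,\psi)=0\quad\text{for all }\psi\in X(W_0).
\end{equation}
By symmetry $\Psi_m=f_{|m|}(\rho,z)Y_m$. It satisfies $\|\Psi_m\|\le C(1+|m|)$, and $M\Psi_m=Y_m$ on $|x'|=L$. In the connected set
\[
\Omega=W_0\cap\{\rho<L\}
\]
it solves the equation and the boundary conditions in \eqref{WW}. In particular it is harmonic in $Q$. It is not constant in $\Omega$, because the condition on $F$ would make the constant zero. Uniqueness in the Cauchy problem for the Laplacian therefore shows that
\begin{equation}\label{nonzero}
f_0(\cdot,0)\quad\text{and}\quad\partial_\rho f_m(\cdot,-h),\ m\ge0,\quad\text{have only isolated zeros in }(0,R_0).
\end{equation}
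Here we used that these functions are analytic and that $f_m(0,z)=0$ for $m\ge1$.

\subsection{Large angular frequencies}

The next proposition says that, near the top of the body, $f_m$ behaves much like $\rho^m$.

\begin{proposition}\label{prop:waves}
Let $L$ be as in Lemma \ref{lem:L} and sufficiently large. There are $m_0\ge1$ and $c_1,C_1>0$ such that, for $m\ge m_0$ and $0<\rho\le r_0$,
\begin{align}
&f_m\ge(c_1\rho)^m,\qquad\partial_\rho f_m\ge\frac m{2\rho}f_m,\qquad|\partial_zf_m|\le\frac m{2r_0}f_m&&\text{if }|z+h|\le r_0,\label{growth}\\
&|f_m|\le(C_1\rho)^m&&\text{if }-h-r_0\le z\le r_0.\label{upper}
\end{align}
\end{proposition}

\begin{proof}
The bound \eqref{upper} follows from \eqref{Taylor} and $\|\Psi_m\|\le Cm$. For \eqref{growth} we first prove that $f_m$ is positive near the top, and then apply Harnack's inequality in dimension $2m+3$. In this proof $m$ is large depending on $L$, the constants $c,C$ may depend on $L$ but not on $m$, and $|\cdot|_2$ is the $L^2$ norm in the water. We write $\Psi=\Psi_m$ and $\sigma=2m/3$.

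A function $u$ of type $m$ satisfies $|\frac m\rho u|_2\le|\nabla u|_2$. The trace inequality in the slab $\{\rho<L,\ -h<z<0\}\subset\Omega$ then gives
\begin{equation}\label{coerc}
\int_{F_L}u^2\le\Big(\frac{L^2}{hm^2}+\frac{2L}m\Big)\int_\Omega|\nabla u|^2\le\frac14\int_\Omega|\nabla u|^2 .
\end{equation}

\emph{Step 1: two weighted estimates.} We use Agmon's identity \cite{Agmon}: for a bounded Lipschitz function $\omega(\rho)$ which is constant for large $\rho$,
\begin{equation}\label{Agmon}
B_0(\omega u,\omega u)=B_0(u,\omega^2u)+|\omega'u|_2^2 .
\end{equation}
Take first $\omega=\big(\max(\rho,3R)^{-\sigma}-L^{-\sigma}\big)_+$. Then $\omega^2\Psi\in X(W_0)$ and $|\omega'|\le\frac23\frac m\rho(\omega+L^{-\sigma})$. By \eqref{Psi}, \eqref{coerc} and \eqref{Agmon},
\[
\tfrac1{\sqrt2}|\nabla(\omega\Psi)|_2\le|\omega'\Psi|_2\le\tfrac23|\nabla(\omega\Psi)|_2+L^{-\sigma}|\nabla\Psi|_2 .
\]
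Since $\frac23<\frac1{\sqrt2}$, we get $|\frac m\rho\omega\Psi|_2\le CmL^{-\sigma}$, and so
\begin{equation}\label{inward}
\|\Psi\|_{L^2(W_0\cap\{\rho<3R\})}\le C(3R/L)^\sigma .
\end{equation}

For $\rho>R$ put $\Psi^\perp=\Psi-(M\Psi)e^z$. On each vertical line this is the $L^2$ projection of $\Psi$ onto the orthogonal complement of $e^z$. Now take $\omega=\chi_1(\rho)\min(\rho,L)^\sigma$, where $\chi_1$ increases from $0$ at $\rho=2R$ to $1$ at $\rho=3R$ and is constant elsewhere. Since $M(\omega^2\Psi^\perp)=0$, it follows from \eqref{Psi} and \eqref{Helm} that $B_0(\Psi^\perp,\omega^2\Psi^\perp)=0$. By \eqref{Johnineq} and \eqref{Agmon},
\[
\tfrac1{\sqrt2}|\nabla(\omega\Psi^\perp)|_2\le|\omega'\Psi^\perp|_2\le\tfrac23|\nabla(\omega\Psi^\perp)|_2+C(3R)^\sigma\|\Psi\|_{L^2(W_0\cap\{\rho<3R\})} .
\]
In view of \eqref{inward}, the function $g=L^{-\sigma}\omega\Psi^\perp$ satisfies
\begin{equation}\label{gsmall}
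|\nabla g|_2\le C(3R/L)^{4m/3},\qquad\Psi=e^zY_m+g\quad\text{on }\rho=L .
\end{equation}

\emph{Step 2: a positive part.} By \eqref{coerc} and the Lax--Milgram lemma, there is a harmonic function $\Psi^e=f^eY_m$ in $\Omega$ which satisfies the boundary conditions in \eqref{WW}, equals $g$ on $\rho=L$, and has $\|\nabla\Psi^e\|_{L^2(\Omega)}\le C|\nabla g|_2$. Write $\Psi-\Psi^e=f^+Y_m$, so that $f^+=e^z$ on $\rho=L$. Testing its equation with $\min(f^+,0)Y_m$ and using \eqref{coerc}, we find $f^+\ge0$.

Let $I_m$ be the modified Bessel function, and in the slab $\{\rho<L,\ -h<z<0\}$ put
\[
f^-=e^{-h}\,\frac{I_m(\pi\rho/h)}{I_m(\pi L/h)}\,\sin\frac{\pi|z|}h .
\]
The function $f^-Y_m$ is harmonic, and $f^-\le f^+$ on the boundary of the slab. Testing with $(f^--f^+)_+Y_m$ gives $f^-\le f^+$ inside. Since $I_m(t)=\frac{(t/2)^m}{m!}(1+O(1/m))$ uniformly for bounded $t$, we conclude that
\begin{equation}\label{onepoint}
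f^+(\rho,-h+R_0/4)\ge c\,(\rho/L)^m .
\end{equation}

\emph{Step 3: Harnack's inequality.} Let $\mathsf B_t$ denote the set $\rho^2+(z+h)^2<t^2$, and let $n=2m+3$. If $fY_m$ is harmonic in $\mathsf B_{R_0}$, then $P=\rho^{-m}f$ is an analytic function of $(\rho^2,z)$ and
\[
\partial_\rho^2P+\frac{2m+1}\rho\,\partial_\rho P+\partial_z^2P=0 .
\]
Regarding $\rho$ as the radial variable of $\RR^{2m+2}$, we see that $P$ is harmonic in a ball of $\RR^n$. Recall that a nonnegative harmonic function in a ball of radius $t$ in $\RR^n$ satisfies $|\nabla P|\le\frac ntP$ at the center.

Let $P^+$, $P^e$ and $P=P^++P^e$ correspond to $f^+$, $f^e$ and $f_m$. Since $P^+\ge0$ in $\mathsf B_{R_0}$, we have $|\nabla P^+|\le\frac{2n}{R_0}P^+$ in $\mathsf B_{R_0/2}$. With \eqref{onepoint} this gives
\[
P^+\ge c\,(e^4L)^{-m}\quad\text{in }\mathsf B_{R_0/2}.
\]
On the other hand, by \eqref{Taylor} and \eqref{gsmall},
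\[
|P^e|\le C\,C_0^m\,(3R/L)^{4m/3}\quad\text{in }\mathsf B_{R_0/2},
\]
where $C_0$ depends only on $R_0$. We take $L$ so large that $C_0(3R/L)^{4/3}\le\frac12(e^4L)^{-1}$. For large $m$ we then have $P\ge\frac12P^+$ in $\mathsf B_{R_0/2}$, which proves the first inequality in \eqref{growth}. As $P$ is positive there, the gradient estimate applies to $P$ itself:
\[
|\nabla\log P|\le\frac{4n}{R_0}\le\frac{12m}{R_0}=\frac m{2r_0}\quad\text{in }\mathsf B_{R_0/4}.
\]
Since $f_m=\rho^mP$, the other two inequalities follow.
\end{proof}

From now on $L$ is fixed as in the proposition. We also fix $a\in(0,r_0/10)$ such that
\begin{equation}\label{a}
3aC_1\le c_1r_0/4,\qquad\text{and we put}\qquad Z=\{\rho\le2a,\ -h\le z\le0\}.
\end{equation}
The spires will stand inside $Z$.

\subsection{Two ring sources without radiation}\label{subsec:rings}

By \eqref{nonzero} there are radii $0<a_1<a_2<a$ such that $\alpha_1=f_0(a_2,0)$ and $\alpha_2=-f_0(a_1,0)$ are both nonzero. Define a measure $\mu$ on $F$ by
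\[
\mu(G)=\sum_{i=1}^2\frac{\alpha_i}{2\pi}\int_0^{2\pi}G(a_i\cos\theta,a_i\sin\theta,0)\,d\theta .
\]
By this choice,
\begin{equation}\label{mu}
\mu(\Psi_m)=0\qquad\text{for all }m\in\ZZ .
\end{equation}

The field of $\mu$ has infinite energy, so we define it by duality. For $g\in L^2(Q_0)$ let $G_g\in X(W_0)$ solve $B_0(G_g,\psi)=\int_{Q_0}g\psi$ for all $\psi\in X(W_0)$. Near the two circles $G_g$ is $H^2$ up to $F$, hence continuous, and $|\mu(G_g)|\le C\|g\|_{L^2}$. There is thus a rotation invariant $\phi_0\in L^2(Q_0)$ with
\begin{equation}\label{phi0}
\int_{Q_0}\phi_0\,g=\mu(G_g),\qquad g\in L^2(Q_0).
\end{equation}
In particular, $-\int_{Q_0}\phi_0\Delta\psi=\mu(\psi)$ for all $\psi\in C_0^\infty(Q)$ such that $\partial_z\psi=0$ at $z=-h$ and $\partial_z\psi=\psi$ at $z=0$. By Weyl's lemma, $\phi_0$ is harmonic in $Q_0$ and extends harmonically across $z=-h$ by even reflection.

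The analytic function $\varphi_0(\rho)=\phi_0|_{z=-h}$ is not constant. Otherwise $\phi_0$ would equal a constant $c$ in $Q_0$, by uniqueness in the Cauchy problem. The last identity would then make $\mu$ equal to $-c$ times area measure on $F\cap Q$, which is absurd. Changing the sign of $\mu$ if needed, we can therefore fix an annulus $A$ with
\begin{equation}\label{A}
A=\{\rho_1<|x'|<\rho_2\},\qquad r_0/2<\rho_1<\rho_2<r_0,\qquad\varphi_0'\ge c_2>0\ \text{ on }[\rho_1,\rho_2].
\end{equation}

\subsection{The space of ripples}

On $A$ let $d=(\rho-\rho_1)(\rho_2-\rho)$ and $q=e^{-1/d}$. For a finite sum $U=\sum u_m\Psi_m$ set
\[
\|U\|_\cH^2=\int_Aq\,|\partial_\rho U(x',-h)|^2dx'=\sum_mu_m^2\|\Psi_m\|_\cH^2 .
\]
This is a norm by \eqref{nonzero}. Let $\cH$ be the completion. The next lemma shows that its elements are harmonic functions near $Z$ and near $A\times\{-h\}$.

\begin{lemma}\label{lem:H}
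For $U\in\cH$ we have
\begin{gather}
\int_Aq\,|\nabla'U(x',-h)|^2dx'\le C\|U\|_\cH^2,\qquad\|U\|_{C^2(Z)}\le C\|U\|_\cH,\label{H12}\\
|\partial^\alpha U(x',z)|\le C_\alpha\,d^{-2-2|\alpha|}q^{-1/2}\|U\|_\cH\qquad\text{if }x'\in A,\ |z+h|\le d^2/2,\label{H3}
\end{gather}
where $d$ and $q$ are evaluated at $x'$.
\end{lemma}

\begin{proof}
We may assume that $U$ is a finite sum. The finitely many terms with $|m|<m_0$ are harmless, so we omit them. By \eqref{growth}, $\frac m\rho f_m\le2\partial_\rho f_m$ on $A\times\{-h\}$, which gives the first bound.

By \eqref{growth} again, $\|\Psi_m\|_\cH\ge c(c_1r_0/2)^{|m|}$. Then \eqref{upper} and \eqref{a} give
\[
|\Psi_m|\le C2^{-|m|}\|\Psi_m\|_\cH\qquad\text{for }\rho\le3a,\ -h-r_0\le z\le r_0 .
\]
We sum over $m$ and use interior estimates for harmonic functions to get the second bound.

For \eqref{H3}, let $\rho=|x'|$ and $t=d(\rho)^2$. The interval $[\rho-4t,\rho+4t]$ lies in $(\rho_1,\rho_2)$. On it $1/d$ differs from $1/d(\rho)$ by at most $8$, so $q$ is comparable to $q(\rho)$. Suppose that $|\rho'-\rho|\le t$, $|z'+h|\le t$ and $\rho+3t\le\rho''\le\rho+4t$. By \eqref{growth},
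\[
f_m(\rho',z')\le e^{mt/(2r_0)}f_m(\rho',-h)\le e^{-mt/(2r_0)}f_m(\rho'',-h)\le e^{-mt/(2r_0)}\partial_\rho f_m(\rho'',-h).
\]
Squaring and averaging over $\rho''$, we obtain
\[
f_m(\rho',z')^2\le Ce^{-mt/r_0}\,t^{-1}q(\rho)^{-1}\|\Psi_m\|_\cH^2 .
\]
Since $\sum_{m\geq 1}e^{-mt/r_0}\le C/t$, the Cauchy--Schwarz inequality gives $|U|\le Ct^{-1}q(\rho)^{-1/2}\|U\|_\cH$ in the ball of radius $t$ about $(x',-h)$. Interior estimates in this ball yield \eqref{H3}.
\end{proof}

The \emph{ripple} associated with $U\in\cH$ is
\[
\zeta_U=q\,\partial_\rho U(\cdot,-h)\ \text{ on }A,\qquad\zeta_U=0\ \text{ outside }A .
\]
From \eqref{H3} and $|\partial^\alpha q|\le C_\alpha d^{-2|\alpha|}q$ we get
\begin{equation}\label{zeta}
|\partial^\alpha\zeta_U|\le C_\alpha\,d^{-4-2|\alpha|}q^{1/2}\|U\|_\cH .
\end{equation}
So $\zeta_U$ is smooth, and $U\mapsto\zeta_U$ is a compact operator from $\cH$ to $C^k(\overline A)$ for every $k$. Consequently
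\[
\cR_\eps=\{\zeta_U:\ \|U\|_\cH\le\eps\}
\]
is a compact convex subset of $C^3(\overline A)$.

It is convenient to flatten the ripples. Fix $\chi_0\in C_0^\infty((-h-r_0,-h+r_0))$ with $\chi_0(-h)=1$. For small $\eps$ and $\zeta\in\cR_\eps$, the map
\[
\Theta_\zeta(x',z)=\big(x',\,z+\zeta(x')\chi_0(z)\big)
\]
is a diffeomorphism from $W_0$ onto $W_\zeta$. It pulls $B$ back to
\begin{equation}\label{Bzeta}
B_0^\zeta(u,\psi)=\int_{W_0}\Gamma_\zeta\nabla u\cdot\nabla\psi-\int_Fu\psi .
\end{equation}
The symmetric matrix $\Gamma_\zeta$ satisfies $\|\Gamma_\zeta-I\|_{C^2}\le C\eps$ and equals $I$ outside $\overline A\times[-h,-h+r_0]$. We always take $\eps$ so small that, for all $\zeta\in\cR_\eps$:
\begin{itemize}
\item $|\zeta|\le d^2/2$ on $A$, which is possible by \eqref{zeta};
\item $\Gamma_\zeta\ge\frac12I$, so that \eqref{Garding} still holds with the coefficient $\Gamma_\zeta$;
\item $B_0^\zeta$ is invertible on $X(W_0)$, and the norm of its inverse is at most twice that for $B_0$.
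\end{itemize}

\section{Resonating spires}\label{sec:spires}

Let $N\ge1$. Place $N$ equally spaced points on each of the circles $|x'|=a_1$ and $|x'|=a_2$, and call them $x_1,\dots,x_{2N}$. Put $\kappa_j=\alpha_i/N$ if $|x_j|=a_i$. Then $\kappa_j\neq0$ and
\begin{equation}\label{Riemann}
\Big|\sum_j\kappa_jG(x_j,0)-\mu(G)\Big|\le\frac CN\|G\|_{C^1(Z)} .
\end{equation}

Let $\lambda<\lambda'$ be the first two Dirichlet eigenvalues of the unit disc $\DD$, and let $\xi>0$ be the first eigenfunction, normalized in $L^2(\DD)$. Fix a compact interval $J\subset(1/\lambda',\infty)$ with $1/\lambda$ in its interior. Fix also a smooth function $\beta:[0,\infty)\to[0,1]$ with $\beta=1$ on $[0,1]$, $\beta<1$ on $(1,\infty)$ and $\beta=0$ on $[2,\infty)$. For $\tau\in J^{2N}$ and $r>0$ the spires are given by
\[
s(x')=s_{r,\tau}(x')=\sum_{j=1}^{2N}(h-\tau_jr^2)\,\beta\big(|x'-x_j|/r\big).
\]
We take $r$ so small that $\tau_jr^2<h$ and that the discs $|x'-x_j|\le3r$ are disjoint and lie in $|x'|<2a$. Above the $j$-th spire there is a layer of water of radius $r$ and thickness $\tau_jr^2$.

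The map $\Theta_\zeta$ takes $W_s$ onto $W_{s+\zeta}$. It pulls $B$ back to the form $B_s^\zeta$ given by \eqref{Bzeta} with $W_s$ in place of $W_0$.

From here on, $C$ does not depend on $\eps$, $N$, $r$, $\tau$ or $\zeta$. The symbol $o(1)$ denotes a quantity which tends to zero as $r\to0$, for fixed $N$ and $\eps$, uniformly in $(\tau,\zeta)\in J^{2N}\times\cR_\eps$.

\subsection{Separation of the layers from the open water}

For $\eta\in H_0^1(\DD)$, let $\eta_j\in X(W_s)$ be equal to $r^{-1}\eta((x'-x_j)/r)$ in the $j$-th layer and to zero elsewhere. Then $\|\eta_j\|^2=\int_\DD(\tau_j|\nabla\eta|^2+\eta^2)$. In particular $\xi_j$ is defined, and we set
\[
\ell_j(u)=\int_Fu\,\xi_j,\qquad\text{so that}\quad\ell_j(\xi_k)=\delta_{jk}.
\]

Let $T_r$ be the union of the discs $|x'-x_j|<2r$, regarded as a subset of $F$, and let $\Sigma_r=T_r\times(-h,0)$. Outside $\Sigma_r$ the domains $W_s$ and $W_0$ agree. Choose a linear extension operator from $\{2<|y|<3\}$ to $\{|y|<3\}$ which is bounded in $L^2$ and in $H^1$ and preserves constants. By Poincar\'e's inequality it is also bounded for the $L^2$ norm of the gradient alone. Given $u\in X(W_s)$, discard its values in $\Sigma_r$ and apply this operator at each height $z\in(-h,0)$, in the variables $y=(x'-x_j)/r$. The operator commutes with $\partial_z$, so by scaling we obtain
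\[
E:X(W_s)\to X(W_0),\qquad Eu=u\ \text{ outside }\Sigma_r,\qquad\|Eu\|\le C\|u\| .
\]

For $u\in X(W_s)$ and $G\in\cE(W_0)$ we have
\begin{equation}\label{defect}
B_0^\zeta(Eu,G)-B_s^\zeta(u,G)=\cD(u,G),
\end{equation}
where
\[
\cD(u,G)=\int_{\Sigma_r}\nabla Eu\cdot\nabla G-\int_{\Sigma_r\cap W_s}\nabla u\cdot\nabla G-\int_{T_r}(Eu-u)\,G .
\]
This depends only on $G|_Z$, and
\begin{equation}\label{defectbound}
|\cD(u,G)|\le C\|u\|\big(\|\nabla G\|_{L^2(\Sigma_r)}+\|G\|_{L^2(T_r)}\big).
\end{equation}

\begin{lemma}\label{lem:compact}
Consider a sequence of parameters with $r\to0$ and $\tau\to\tau^*$, and a sequence of functions $u\in X(W_s)$ with bounded norms. There are $u_*\in X(W_0)$ and $v_1,\dots,v_{2N}\in H_0^1(\DD)$ such that, along a subsequence, $Eu\rightharpoonup u_*$ and
\begin{gather}
\int_{F_L}u^2\to\int_{F_L}u_*^2+\sum_j\int_\DD v_j^2,\qquad\ell_j(u)\to\int_\DD v_j\xi,\label{lim1}\\
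B_s^\zeta(u,\eta_j)\to\int_\DD\big(\tau_j^*\nabla v_j\cdot\nabla\eta-v_j\eta\big)\qquad\text{for all }\eta\in H_0^1(\DD).\label{lim2}
\end{gather}
\end{lemma}

\begin{proof}
We may assume that $Eu\rightharpoonup u_*$, so that $Eu\to u_*$ in $L^2(F_L)$. In particular, the $L^2$ norm of $Eu$ on the discs $|x'-x_j|<3r$ of $F$ tends to zero. Fix $j$, and for $|y|<3$ put
\[
u^0(y)=r\,u(x_j+ry,0),\qquad u^t(y)=\frac rt\int_{-t}^0u(x_j+ry,z)\,dz .
\]
On any open set of points $y$ where the water is at least $t$ deep,
\begin{equation}\label{averages}
\|u^0\|_{L^2}\le\|u\|,\qquad\|u^t-u^0\|_{L^2}^2\le t\|u\|^2,\qquad\|\nabla u^t\|_{L^2}^2\le\frac{r^2}t\|u\|^2 .
\end{equation}

The choice $t=\tau_jr^2$ is allowed on all of $\{|y|<3\}$. Along a subsequence, these averages converge weakly in $H^1$ to some $v_j$, and $u^0\to v_j$ in $L^2$. For any $k\in(1,2)$, the choice $t=r$ is allowed on $\{k<|y|<3\}$ when $r$ is small. By \eqref{averages}, $v_j$ is therefore constant on $\{1<|y|<3\}$. The constant is zero, because $u=Eu$ for $2<|y|<3$. Hence $v_j\in H_0^1(\DD)$, and \eqref{lim1} follows. Finally,
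\[
B_s^\zeta(u,\eta_j)=\int_\DD\big(\tau_j\nabla u^{\tau_jr^2}\cdot\nabla\eta-u^0\eta\big),
\]
which gives \eqref{lim2}.
\end{proof}

\subsection{A forced problem}

We want $B_s^\zeta$ to become degenerate, so we work with a modification of finite rank,
\[
B^+(u,\psi)=B_s^\zeta(u,\psi)+\sum_j\ell_j(u)\ell_j(\psi).
\]

\begin{proposition}\label{prop:forced}
For small $r$ and all $(\tau,\zeta)\in J^{2N}\times\cR_\eps$, there is a unique $u\in X(W_s)$ with
\begin{equation}\label{forced}
B^+(u,\psi)=\sum_j\kappa_j\ell_j(\psi)\qquad\text{for all }\psi\in X(W_s).
\end{equation}
It has the form
\begin{equation}\label{asym}
u=\sum_j\frac{\kappa_j}{\lambda\tau_j}\,\xi_j+u',\qquad\|u'\|=o(1).
\end{equation}
\end{proposition}

\begin{proof}
We claim that $B^+$ is invertible for small $r$, with a uniformly bounded inverse. It is Fredholm of index zero. So if the claim fails, there is a sequence with $r\to0$, $\tau\to\tau^*$, $\zeta\to\zeta^*\in\cR_\eps$ and $\|u\|=1$ along which the norm of the functional $B^+(u,\cdot)$ tends to zero. Let $u_*$ and $v_j$ be given by Lemma \ref{lem:compact}.

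Test first with the restriction of a fixed $G\in X(W_0)$. The measures of $\Sigma_r$ and $T_r$ tend to zero, so $\ell_j(G)\to0$, and $\cD(u,G)\to0$ by \eqref{defectbound}. From \eqref{defect} we get $B_0^{\zeta^*}(u_*,G)=0$. Hence $u_*=0$. Testing next with $\eta_j$ for $\eta=v_j$, we find
\[
\int_\DD\big(\tau_j^*|\nabla v_j|^2-v_j^2\big)+\Big(\int_\DD v_j\xi\Big)^2=0 .
\]
This quadratic form is positive definite because $\tau_j^*\lambda'>1$, so $v_j=0$. By \eqref{lim1}, $\int_{F_L}u^2\to0$. Since $B_s^\zeta(u,u)\le B^+(u,u)\to0$, inequality \eqref{Garding} gives $\|u\|\to0$. This contradiction proves the claim.

For $v\in H_0^1(\DD)$ we have $\int\nabla v\cdot\nabla\xi=\lambda\int v\xi$. Lemma \ref{lem:compact}, applied to an arbitrary bounded sequence of functions $\psi$, therefore shows that
\[
\big|B^+(\xi_j,\psi)-\lambda\tau_j\ell_j(\psi)\big|\le o(1)\|\psi\| .
\]
Thus the sum in \eqref{asym} solves \eqref{forced} up to an error of norm $o(1)$, and \eqref{asym} follows from the claim.
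\end{proof}

\subsection{The field away from the spires}

Let $u$ be the solution of \eqref{forced}. Put $\gamma=r\int_\DD\xi>0$, and define
\[
\phi=\gamma^{-1}Eu,\qquad\varphi=\phi(\cdot,-h),\qquad
S(G)=\gamma^{-1}\Big[\cD(u,G)+\sum_j\big(\kappa_j-\ell_j(u)\big)\ell_j(G)\Big].
\]
By \eqref{defect} and \eqref{forced},
\begin{equation}\label{source}
B_0^\zeta(\phi,G)=S(G)\qquad\text{for all }G\in X(W_0).
\end{equation}
So $S$ is the source through which the spires act on the open water.

\begin{proposition}\label{prop:field}
We have
\begin{align}
|S(G)-\mu(G)|&\le\big(CN^{-1}+o(1)\big)\|G\|_{C^1(Z)},\label{Smu}\\
\|\nabla\varphi-\nabla\varphi_0\|_{L^\infty(A)}&\le C(\eps+N^{-1})+o(1).\label{phiclose}
\end{align}
\end{proposition}

\begin{proof}
Let $\|G\|_{C^1(Z)}\le1$. For fixed $N$, the sets $\Sigma_r$ and $T_r$ have measure $O(r^2)$, so \eqref{defectbound} gives $\cD(u',G)=r\,o(1)$. Next, $E\xi_j=0$ and the $j$-th layer has volume $O(r^4)$. Hence
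\[
\cD(\xi_j,G)=\ell_j(G)+O(r^2),\qquad\ell_j(G)=\gamma\,G(x_j,0)+O(r^2).
\]
By \eqref{asym}, $\ell_j(u)=\kappa_j/(\lambda\tau_j)+o(1)$. The terms containing $\tau_j$ therefore cancel in $S$, leaving $S(G)=\sum_j\kappa_jG(x_j,0)+o(1)$. With \eqref{Riemann} this proves \eqref{Smu}.

Let $\cO=\{r_0/3<\rho<2r_0,\ -h<z<-h+2r_0\}$, and let $g\in L^2(\cO)$ have norm one. Define $G_g^\zeta$ as we defined $G_g$ in Section \ref{subsec:rings}, with $B_0^\zeta$ in place of $B_0$. Then $\|G_g^\zeta\|\le C$ and $\|G_g^\zeta-G_g\|\le C\eps$. In $\{\rho<r_0/3,\ -h<z<0\}$ both functions are harmonic and satisfy the boundary conditions in \eqref{WW}. The same two bounds thus hold in $C^1(Z)$. By \eqref{source}, \eqref{phi0} and \eqref{Smu},
\[
\Big|\int_\cO(\phi-\phi_0)\,g\Big|=\big|S(G_g^\zeta)-\mu(G_g)\big|\le C(\eps+N^{-1})+o(1).
\]
This bounds $\|\phi-\phi_0\|_{L^2(\cO)}$.

In $\cO$ we have $\operatorname{div}(\Gamma_\zeta\nabla\phi)=0$ and $\Delta\phi_0=0$, each with zero conormal derivative at $z=-h$. Moreover $\phi_0$ is smooth on $\overline\cO$ and $\|\Gamma_\zeta-I\|_{C^2}\le C\eps$. The local Schauder estimate at the boundary gives
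\[
\|\nabla\varphi-\nabla\varphi_0\|_{L^\infty(A)}\le C\big(\|\phi-\phi_0\|_{L^2(\cO)}+\eps\big),
\]
and \eqref{phiclose} follows.
\end{proof}

\section{The trapping body}

\subsection{The fixed point (Proof of Theorem \ref{thm:main}: part 1)}\label{subsec:fixed}

Given $(\tau,\zeta)\in J^{2N}\times\cR_\eps$, let $u$, $\varphi$ and $S$ be as above. For $U,V\in\cH$ define
\[
\cK(U,V)=\int_A\zeta_U\,\nabla\varphi\cdot\Big(\int_0^1\nabla'V\big(x',-h+t\zeta(x')\big)\,dt\Big)dx'.
\]
We compare this form with
\[
\cK_0(U,V)=\int_Aq\,\varphi_0'(\rho)\,\partial_\rho U(x',-h)\,\partial_\rho V(x',-h)\,dx',
\]
which is bounded and, by \eqref{A}, satisfies $\cK_0(U,U)\ge c_2\|U\|_\cH^2$. For $\zeta,\zeta'\in\cR_\eps$ and $0\le t\le1$, estimate \eqref{H3} with $|\alpha|=2$ gives
\begin{equation}\label{shift}
\int_Aq\,\big|\nabla'V(x',-h+t\zeta)-\nabla'V(x',-h+t\zeta')\big|^2dx'\le C\|V\|_\cH^2\int_Ad^{-12}|\zeta-\zeta'|^2dx' .
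\end{equation}
For $\zeta'=0$ the last integral is at most $C\eps^2$, by \eqref{zeta}. Together with \eqref{H12} and \eqref{phiclose}, this shows that
\begin{equation}\label{Kclose}
|\cK(U,V)-\cK_0(U,V)|\le\big(C(\eps+N^{-1})+o(1)\big)\|U\|_\cH\|V\|_\cH .
\end{equation}
By \eqref{mu} and \eqref{H12}, $\mu$ vanishes on $\cH$. So \eqref{Smu} gives
\begin{equation}\label{Ssmall}
|S(V)|\le\big(CN^{-1}+o(1)\big)\|V\|_\cH,\qquad V\in\cH .
\end{equation}

We now choose $\eps$ small, then $N$ large, and then $r$ small, so that for all $(\tau,\zeta)$ the factor in \eqref{Kclose} is at most $c_2/2$ and the factor in \eqref{Ssmall} is at most $c_2\eps/2$. By the Lax--Milgram lemma there is a unique $U\in\cH$ such that
\begin{equation}\label{control}
\cK(U,V)=-S(V)\qquad\text{for all }V\in\cH,
\end{equation}
and $\|U\|_\cH\le\eps$. We also put
\[
\tilde\tau_j=\tau_j+\frac1\lambda\Big(1-\frac{\kappa_j}{\ell_j(u)}\Big).
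\]
By \eqref{asym}, $\ell_j(u)\ne0$ for small $r$, and $\tilde\tau_j=1/\lambda+o(1)$. After decreasing $r$ once more we have $\tilde\tau\in J^{2N}$. We fix this $r$. Then
\[
\Phi(\tau,\zeta)=(\tilde\tau,\zeta_U)
\]
maps the compact convex set $J^{2N}\times\cR_\eps\subset\RR^{2N}\times C^3(\overline A)$ into itself.

Let us check that $\Phi$ is continuous. The domains $W_s$ for different $\tau$ are identified by stretching linearly each vertical segment between the spires and $F$. This is the identity on $F$ and outside $\Sigma_r$, and it depends smoothly on $\tau$. After this identification $B^+$ depends continuously on $(\tau,\zeta)$ in operator norm. So $u$ and $\phi$ are continuous in the energy norm, and $S$ is continuous in the dual of $C^2(Z)$, hence in the dual of $\cH$. By the Schauder estimate, $\varphi$ is continuous in $C^1(\overline A)$. The last integral in \eqref{shift} tends to zero as $\zeta'\to\zeta$, by \eqref{zeta} and dominated convergence. Thus $\cK$ is continuous in operator norm, and so $U$, $\zeta_U$ and $\tilde\tau$ are continuous.

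By Schauder's fixed point theorem there is $(\tau,\zeta)$ with $\Phi(\tau,\zeta)=(\tau,\zeta)$, that is,
\begin{equation}\label{fixed}
\ell_j(u)=\kappa_j\quad\text{for all }j,\qquad\zeta=\zeta_U .
\end{equation}

\subsection{Absence of radiation (Proof of Theorem \ref{thm:main}: part 2)}\label{subsec:norad}

Take $b=s+\zeta$ at the fixed point. The two terms are smooth and have disjoint supports in $|x'|<r_0$. Since $0\le s<h$ and $|\zeta|\le d^2/2<r_0<\delta$, we have $-\delta<b<h$.

By \eqref{forced} and \eqref{fixed}, $u\ne0$ and $B_s^\zeta(u,\psi)=0$ for all $\psi\in X(W_s)$. In other words, $u\circ\Theta_\zeta^{-1}$ is a nonzero element of the kernel of $B$ on $X(W_b)$. Each standing wave $\Psi=\Psi_m$ is harmonic in $Q$, so it defines an element of $\cE(W_b)$, and $M\Psi=Y_m$ on $|x'|=L$. By Lemma \ref{lem:crit}, it only remains to prove that
\begin{equation}\label{goal}
B_s^\zeta(u,\Psi\circ\Theta_\zeta)=0 .
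\end{equation}
The map $\Theta_\zeta$ is the identity on $Z$, so \eqref{defect} and \eqref{fixed} give
\begin{equation}\label{last}
\gamma^{-1}B_s^\zeta(u,\Psi\circ\Theta_\zeta)=B_0^\zeta(\phi,\Psi\circ\Theta_\zeta)-S(\Psi).
\end{equation}

To compute the first term on the right, take a smooth cutoff $\chi_A$ which equals one on $\overline A\times[-h-r_0,-h+r_0]$ and is supported in $\{r_0/3<\rho<2r_0,\ |z+h|<2r_0\}$. The function $(1-\chi_A)\phi$ belongs to $X(W_0)$ and vanishes wherever $\Theta_\zeta$ is not the identity. By \eqref{Psi} it contributes zero. For $\chi_A\phi$ we return to the domain $W_\zeta$ and apply Green's formula. This gives the integral of $\varphi\,\partial_n\Psi$ over the part of the graph $z=-h+\zeta(x')$ with $x'\in A$, where $n$ points into the body. Since $\Psi$ is harmonic and $\partial_z\Psi=0$ at $z=-h$, on this graph
\[
\partial_n\Psi\,dS=\big(\nabla\zeta\cdot\nabla'\Psi-\partial_z\Psi\big)\,dx'=\operatorname{div}\Big(\int_{-h}^{-h+\zeta(x')}\nabla'\Psi\,dz\Big)dx'.
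\]
We integrate by parts in $x'$ and use $\zeta=\zeta_U$ to find
\[
B_0^\zeta(\phi,\Psi\circ\Theta_\zeta)=-\int_A\nabla\varphi\cdot\Big(\int_{-h}^{-h+\zeta}\nabla'\Psi\,dz\Big)dx'=-\cK(U,\Psi).
\]
By \eqref{control} this equals $S(\Psi)$, so \eqref{last} yields \eqref{goal}. Therefore $u\circ\Theta_\zeta^{-1}$ is a trapped mode of $D_b$, and Theorem \ref{thm:main} is proved.\qed

\end{document}
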